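# The asymptotic formula in Waring's problem with shifts in $k^2-3k+O(\sqrt k)$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the expected asymptotic formula for the number of solutions of $|(x_1-\theta_1)^k+\dots+(x_s-\theta_s)^k-\tau|<\eta$ when $s>k^2-3k+20\sqrt k$. Together with a second bound, which is better for small $k$, this improves the results of Chow and Biggs for every $k\ge3$. The underlying mean value estimate is uniform in the shift. It therefore also improves, for large $k$, the Bourgain–Wooley bound $k^2-k+O(\sqrt k)$ for the asymptotic formula in the classical Waring problem.

## 1. Introduction

Fix integers $s>k\ge3$, shifts $\theta_1,\dots,\theta_s\in(0,1)$ with $\theta_1$ irrational, and $0<\eta\le1$. Let $\mathcal N(\tau)$ be the number of solutions in positive integers of
$$|(x_1-\theta_1)^k+\dots+(x_s-\theta_s)^k-\tau|<\eta .$$
The expected asymptotic formula, as $\tau\to\infty$, is
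$$\mathcal N(\tau)=2\eta\,\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\tau^{s/k-1}+o(\tau^{s/k-1}).\tag{1.1}$$

### Previous results

Chow proved (1.1) for $s\ge11$ when $k=3$ [5], and for $s\ge2k^2-2k+3$ when $k\ge4$ [6]. Biggs [2] improved the latter condition to $s\ge k^2+(3k-1)/4$. She also showed that a hypothetical "shifted Hua's lemma" would give $k^2+k/2+O(\sqrt k)$. These are the best results on (1.1) known to us.

For the classical Waring problem, let $\widetilde G(k)$ be the least number of variables from which the Hardy–Littlewood asymptotic formula holds. Put
$$s_1(k)=k^2-k-3+\min_{\substack{l\in\mathbb Z\\2\le l\le k}}\Big(l+\frac{2k+2}{l}\Big)=k^2-k+O(\sqrt k).$$
Bourgain [3] and Wooley [15, §14] showed that $\widetilde G(k)\le\lfloor s_1(k)\rfloor+1$, and to our knowledge this remains the record for large $k$. The recent theorem $G(k)\ll k$ of Chow and Dietmann [7] concerns the existence of representations. It restricts the variables multiplicatively and gives neither asymptotic formula.

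### New results

Put
$$s_2(k)=k^2-3k+20\sqrt k,\qquad s^*(k)=\min\{s_1(k),s_2(k)\}.$$

**Theorem 1.** *The formula (1.1) holds whenever $k\ge3$ and $s>s^*(k)$.*

The least admissible values of $s$ compare as follows.

| $k$ | 3 | 4 | 5 | 6 | 7 | 8 | 10 | 100 | 1000 |
|---|---|---|---|---|---|---|---|---|---|
| [5], [2] | 11 | 19 | 29 | 41 | 54 | 70 | 108 | 10075 | 1000750 |
| Theorem 1 | 9 | 16 | 25 | 35 | 48 | 62 | 97 | 9901 | 997633 |

Theorem 1 rests on a mean value estimate of the optimal order of magnitude. Write $e(z)=e^{2\pi iz}$ and
$$f_\theta(\alpha)=\sum_{1\le x\le P}e\big(\alpha(x-\theta)^k\big).$$

**Theorem 2.** *Let $k\ge3$, $T\ge1$ and $p>s^*(k)$. Uniformly for $0\le\theta<1$,*
$$\int_{-T}^T|f_\theta(\alpha)|^p\,d\alpha\ll_{k,p,T}P^{p-k}.$$

The case $\theta=0$ gives the following.

**Corollary 3.** *For $k\ge3$ one has $\widetilde G(k)\le\lfloor k^2-3k+20\sqrt k\rfloor+1$.*

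We have $s_2(k)<s_1(k)$ for all $k\ge77$. The constant 20 is not optimised, and the method also passes $s_1(k)$ for some smaller $k$; see the remark in §5.

### Method

The bound $s_1(k)$ comes from adapting known methods to the shifted problem. These are Bourgain's version of Hua's lemma [3], whose adaptation (Lemma 6) proves Biggs's hypothesis, and Wooley's averaging over translations [13], which Biggs also used.

The bound $s_2(k)$ needs a new estimate, Proposition 8. If $f_\theta(\alpha)$ is large, then on average so is the sum over a progression $x=y+qu$. Vinogradov's mean value theorem limits the number of essentially different polynomials in $u$ that have a large sum. With $q=1$, each $\alpha$ produces about $P$ such polynomials. We let $q$ run over primes of size $Q=P^{1-\nu}$, which produces about $PQ$.

The difficulty is to show that these polynomials rarely coincide, since $\alpha$ can no longer be read off from the leading coefficient $\alpha q^k \bmod 1$. We use an auxiliary integer polynomial that is very small at $\theta$. In the manner of Thue and Pisot, it turns approximate coincidences into exact linear recurrences. Coincidences on a single progression are then controlled by the Halász–Montgomery method. A related large values estimate, for the fibres of $\alpha\mapsto m^k\alpha$, appears in [7, §3].

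### Conventions

Throughout, $K=k(k+1)$, $P$ is a sufficiently large integer, and $\|\cdot\|$ is the distance to the nearest integer. Statements involving $\varepsilon$ hold for every $\varepsilon>0$. In §§3–5, implied constants may depend on $k,T,\varepsilon$ and other fixed parameters, but not on $\theta\in[0,1)$.

We write $f=f_\theta$ and $\phi(x)=(x-\theta)^k$. For $\lambda\ge1$ put
$$\mathcal E(\lambda)=\{\alpha\in[-T,T]:|f(\alpha)|\ge P/\lambda\},\qquad \mu(\lambda)=P^k\operatorname{meas}\mathcal E(\lambda).$$
If every $P^{-k}$-separated subset of a measurable set has at most $R$ points, then that set has measure at most $2RP^{-k}$.

## 2. Quoted results

**(V) Vinogradov's mean value theorem** [4, 14, 15]. For $d\ge1$ and $X\ge 1$,
$$\int_{[0,1]^d}\Big|\sum_{1\le u\le X}e(b_1u+\dots+b_du^d)\Big|^{d(d+1)}d\mathbf b\ll X^{d(d+1)/2+\varepsilon}.$$

**(D) Decoupling** ([4]; this is a special case of [10, Lemma 3.6]). Let $\gamma:[1,2]\to\mathbb R^j$ be smooth, with $\det(\gamma',\dots,\gamma^{(j)})$ nowhere zero. Let the points $t_r\in[1,2]$ be $1/X$-separated, and let $\widehat{F_r}$ be supported within distance $O(X^{-j})$ of $\gamma(t_r)$. Then, with $p=j(j+1)$,
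$$\Big\|\sum_rF_r\Big\|_{L^p(\mathbb R^j)}\ll X^\varepsilon\Big(\sum_r\|F_r\|_{L^p(\mathbb R^j)}^2\Big)^{1/2}.$$

**(B) Very large Weyl sums.** Let $\Sigma=\sum_{1\le x\le P}e(\alpha_1x+\dots+\alpha_kx^k)$. For integers $q\ge1,a_1,\dots,a_k$ with $(q,a_1,\dots,a_k)=1$, put
$$Y=q+\sum_{j=1}^kP^j|q\alpha_j-a_j|.$$
Then $\Sigma\ll Pq^\varepsilon Y^{-1/k}+Y$, by [12, Theorems 7.1–7.3]. If $|\Sigma|\ge P^{1-1/(4k^2)}$, then such integers exist with $Y\ll P^{1/4}$, by [1, Theorem 4].

**(S) Selberg's functions** (see [11]). For $T>0$ there are continuous integrable functions $w_-\le\mathbf 1_{(-\eta,\eta)}\le w_+$ such that $\widehat w_\pm$ is supported in $[-T,T]$ and $\widehat w_\pm(0)=2\eta\pm1/T$.

We also use Weil's bound $\sum_{x\bmod q}e(F(x)/q)\ll_k q^{1/2}$. Here $q>k$ is prime, and $F\in\mathbb Z[X]$ has degree at most $k$ and is non-constant modulo $q$.

## 3. First estimates for large values

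For $N\ge1$ and $\mathbf b\in(\mathbb R/\mathbb Z)^d$ put
$$S_N(\mathbf b)=\max_J\Big|\sum_{u\in J}e(b_1u+\dots+b_du^d)\Big|,$$
where $J$ runs over the subintervals of $[1,2N]$. Call $\mathbf b$ and $\mathbf b'$ **close** if $\|b_i-b_i'\|\le N^{-i}$ for $1\le i\le d$.

**Lemma 4.** *Let $\mathbf b_1,\dots,\mathbf b_R$ be a list in which every pairwise close sublist has at most $M$ entries. Then*
$$\frac1R\sum_{r=1}^RS_N(\mathbf b_r)\ll N^{1+\varepsilon}(M/R)^{1/(d(d+1))}.$$

*Proof.* Put $p=d(d+1)$, and let $\Sigma(\mathbf b)$ be the sum over all $1\le u\le2N$. By orthogonality,
$$S_N(\mathbf b)\le\int_0^1|\Sigma(b_1+\xi,b_2,\dots,b_d)|\min(2N,\|\xi\|^{-1})\,d\xi .$$
Minkowski's inequality and (V) therefore give $\int S_N^p\ll N^{p/2+\varepsilon}$.

Partition the torus into boxes with sides $\lceil N\rceil^{-i}$, $1\le i\le d$. Each box has volume $\gg N^{-p/2}$ and contains at most $M$ entries of the list. For two points of the same box, the phases differ modulo 1 by a polynomial with derivative $O(1/N)$ on $[1,2N]$. By partial summation, the values of $S_N$ at the two points are comparable. Hence
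$$\sum_rS_N(\mathbf b_r)^p\ll MN^{p/2}\int S_N^p\ll MN^{p+\varepsilon},$$
and Hölder's inequality finishes the proof. ∎

For integers $-P<y\le0$ and $q\ge1$, put $t=(y-\theta)/q$. Let $\mathbf b(\alpha;y,q)\in(\mathbb R/\mathbb Z)^k$ be the vector of coefficients of $u,\dots,u^k$ in
$$\alpha\phi(y+qu)=\sum_{j=0}^k\binom kj\alpha q^kt^j\,u^{k-j}.\tag{3.1}$$
This vector is additive in $\alpha$. If $qN\ge P$, then
$$\Big|\sum_{\substack{1\le x\le P\\x\equiv y\ (\mathrm{mod}\ q)}}e(\alpha\phi(x))\Big|\le S_N(\mathbf b(\alpha;y,q)).\tag{3.2}$$

**Lemma 5.** *Let $1\le\lambda\le P^{1/(4k^2)}$. For each $\alpha\in\mathcal E(\lambda)$ there are integers $q\ge1$, $a$, $a'$ with*
$$q+P^k|q\alpha-a|+P^{k-1}|qk\theta\alpha-a'|\ll\lambda^{k+\varepsilon}.$$
*In particular, $\mu(\lambda)\ll\lambda^{2k+\varepsilon}$ in this range.*

*Proof.* The two leading coefficients of $\alpha\phi(x)$ are $\alpha$ and $-k\theta\alpha$. By (B) we have $P/\lambda\ll PY^{\varepsilon-1/k}+P^{1/4}$, so $Y\ll\lambda^{k+\varepsilon}$. This gives the first claim. The second follows from the elementary bound
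$$\operatorname{meas}\{|\alpha|\le T:\ \|q\alpha\|\le HP^{-k}\text{ for some }1\le q\le H\}\ll H^2P^{-k}.\tag{3.3}$$
∎

**Lemma 6 (shifted Hua's lemma).** *For $1\le j\le k$ and fixed $\zeta>0$,*
$$\int_{\mathbb R}|f(\alpha)|^{j(j+1)}\Big(\frac{\sin\pi\zeta\alpha}{\pi\zeta\alpha}\Big)^2d\alpha\ll P^{j^2+\varepsilon}.$$
*Consequently $\mu(\lambda)\ll P^{k-j+\varepsilon}\lambda^{j(j+1)}$.*

*Proof.* Put $n=j(j+1)/2$. By dyadic decomposition, it suffices to treat $F(\alpha)=\sum_{x\in I}e(\alpha\phi(x))$, where $I$ is a set of integers with $X<x-\theta\le2X$ and $1\le X\le P$.

Put $t_x=(x-\theta)/X$ and $\gamma(t)=(t,\dots,t^{j-1},t^k)$. The determinant in (D) is a nonzero multiple of $t^{k-j}$. Choose $\psi$ on $\mathbb R^j$ such that $\widehat\psi$ is smooth, even, positive on the open ball of radius $\zeta$, and zero elsewhere. Then $\psi$ is real. The Fourier transform of $\psi^{2n}$ is nonnegative, and is $\gg1$ on the closed ball of radius $\zeta$.

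Apply (D) to the functions $e(\xi\cdot\gamma(t_x))\psi(X^{-j}\xi)$ and expand the $2n$-th power. This shows that $O(X^{n+\varepsilon})$ tuples $\mathbf x\in I^{2n}$ satisfy
$$\Big|\sum_{i=1}^n\big(\gamma(t_{x_i})-\gamma(t_{x_{n+i}})\big)\Big|\le\zeta X^{-j}.$$
By the binomial theorem, these tuples include all solutions of
$$\sum_{i=1}^n(x_i^l-x_{n+i}^l)=0\quad(1\le l<j),\qquad\Big|\sum_{i=1}^n\big(\phi(x_i)-\phi(x_{n+i})\big)\Big|\le\zeta.\tag{3.4}$$

Write $F^n=\sum_{\mathbf v}F_{\mathbf v}$, grouping the terms according to $\mathbf v=(\sum_{i\le n}x_i^l)_{1\le l<j}$. There are $O(X^{j(j-1)/2})$ groups, so
$$|F|^{2n}\ll X^{j(j-1)/2}\sum_{\mathbf v}|F_{\mathbf v}|^2.$$
The kernel in the lemma has a bounded Fourier transform supported in $[-\zeta,\zeta]$. Its integral against $\sum_{\mathbf v}|F_{\mathbf v}|^2$ is therefore at most a constant times the number of solutions of (3.4). Since $j(j-1)/2+n=j^2$, the first claim follows. For the second, take $\zeta=1/(2T)$ and apply Chebyshev's inequality. ∎

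**Lemma 7.** *For all $\lambda\ge1$ we have $\mu(\lambda)\ll P^\varepsilon(\lambda^{2K/3}+\lambda^KP^{-1})$.*

*Proof.* Let $1\le H\le P$. Let $Z(\alpha)$ count the integers $1\le d\le P$ with $\|dk\alpha\|\le P^{1-k}$.

Suppose that $Z(\alpha)\ge P/H$. If $|dk\alpha-a|$ and $|d'k\alpha-a'|$ are both at most $P^{1-k}$, with $1\le d,d'\le P$, then $|ad'-a'd|\le2P^{2-k}<1$. So all the fractions $a/d$ equal one reduced fraction, with denominator $r$ say. The largest $d$ is $lr$ for some $l\ge P/H$. Hence $r\le H$ and $\|rk\alpha\|\le HP^{-k}$. By (3.3), such $\alpha\in[-T,T]$ form a set of measure $O(H^2P^{-k})$.

Now take $R$ points of $\mathcal E(\lambda)$ that are $P^{-k}$-separated and satisfy $Z(\alpha)<P/H$. With $N=P$, list the $RP$ vectors $\mathbf b(\alpha;y,1)$ for $-P<y\le0$. In a pairwise close sublist, the coefficient of $u^k$ allows $O(1)$ values of $\alpha$. For each of them, the coefficient of $u^{k-1}$ allows at most $1+Z(\alpha)\ll P/H$ values of $y$. By (3.2) and Lemma 4,
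$$P/\lambda\ll P^{1+\varepsilon}(RH)^{-1/K}.$$
Thus $\mu(\lambda)\ll H^2+P^\varepsilon\lambda^K/H$. Choose $H=\min(P,\lambda^{K/3})$. ∎

## 4. Averaging over progressions

**Proposition 8.** *Let $m,h$ be positive integers with*
$$m(m+1)\ge2k,\qquad m<h\le k/2,\qquad 3(h-m)<k.\tag{4.1}$$
*Put*
$$\nu=\frac mh,\qquad \ell_0=\Big\lfloor\frac2\nu\Big\rfloor,\qquad\rho=\frac{1-\nu}{\ell_0(\ell_0-1)},$$
*and fix $0<\sigma_0<\rho/2$. Then, for $1\le\lambda\le P^{\sigma_0}$,*
$$\mu(\lambda)\ll P^{2h-m+4}+\lambda^{K+2}P^{\nu-2+\varepsilon}.$$

Throughout this section, $N=P^\nu$ and $Q=P^{1-\nu}$, and closeness refers to this $N$. Thus
$$NQ=P,\qquad N^h=P^m,\qquad Q^h=P^{h-m}.$$
Since $\ell_0\ge2$ and $\ell_0\nu\ge1$, we have
$$\rho\le(1-\nu)/2,\qquad\rho\le\nu/\ell_0.\tag{4.2}$$
A **pair** means $(y,q)$ with $y\in(-P,0]$ an integer and $q\in(Q,2Q]$ a prime. For every pair we have $q>k$ and $|t|\le N$, where $t=(y-\theta)/q$.

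### 4.1. The auxiliary polynomial

There are more than $P^{m(m+1)/2}\ge P^k$ integer polynomials $\sum_{i<m}G_iX^i$ with $0\le G_i\le P^{m-i}$. Their values at $\theta$ lie in $[0,mP^m]$, so two of these values differ by at most $mP^{m-k}$. Subtract the two polynomials and divide by the content. This gives a primitive polynomial $G=\sum_{i<m}G_iX^i\in\mathbb Z[X]$ with
$$|G_i|\le P^{m-i},\qquad |G(\theta)|\le mP^{m-k}.\tag{4.3}$$
It is non-constant, because $|G(\theta)|<1$. We fix $G$.

For a pair $(y,q)$ write $g(X)=G(y-qX)=\sum_{i<m}g_iX^i$. Then
$$g_0=G(y),\qquad q^i\mid g_i,\qquad g_i\ll P^mN^{-i},\qquad g(t)=G(\theta).\tag{4.4}$$
Call the pair **good** if
$$q\nmid G(y)\qquad\text{and}\qquad\|dt\|>\frac1{5Q^2}\quad\text{for all integers }1\le d\le Q.\tag{4.5}$$

For given $q$, both conditions depend only on $y\bmod q$, and *they exclude at most $m$ residue classes*. Indeed, the first excludes at most $m-1$ classes, since $G$ is primitive. Suppose that the second fails for $(y,d)$ and for $(y',d')$. Then there are integers $b,b'$ with
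$$|dy-qb-d\theta|\le\frac2{5Q},\qquad|d'y'-qb'-d'\theta|\le\frac2{5Q}.$$
The integer $d'(dy-qb)-d(d'y'-qb')$ has absolute value at most $4/5$, so it vanishes. Hence $q\mid dd'(y-y')$. Since $d,d'<q$, we get $y\equiv y'\pmod q$.

**Lemma 9.** *Let $(y,q)$ be good and let $c\in\{h,2h\}$. Suppose that $B\ll N^{c-h}Q^k$, and that integers $a_j$ satisfy*
$$a_j=Bt^j+O(N^{c-h+j-k})\qquad(0\le j\le k-c+m).$$
*Then*
$$\sum_{i<m}g_ia_{i+j}=0\qquad(0\le j<k-c),\tag{4.6}$$
*and $a_jq^{j+c-k}$ is an integer for every $j$.*

*Proof.* For $0\le j<k-c$, (4.3) and (4.4) give
$$\sum_{i<m}g_ia_{i+j}=Bt^jG(\theta)+O(P^mN^{c-h+j-k})\ll N^{c+j-k}\le N^{-1}.$$
The left side is an integer, so (4.6) holds.

The last claim is trivial for $j\ge k-c$. For smaller $j$ we use downward induction. By (4.6),
$$g_0\,a_jq^{j+c-k}=-\sum_{1\le i<m}(g_iq^{-i})\big(a_{i+j}q^{i+j+c-k}\big).$$
The right side is an integer and $q\nmid g_0$, so $a_jq^{j+c-k}$ is an integer. ∎

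### 4.2. Coincidences between different progressions

**Lemma 10.** *There is a set $\mathcal X\subset[-T,T]$ of measure $O(P^{2h-m+4-k})$ with the following property. Let $\alpha\in[-T,T]\setminus\mathcal X$ and let $(y,q)$ be good. Then there are fewer than $m$ pairs $(y',q')$ such that $\mathbf b(\alpha;y,q)$ is close to $\mathbf b(\alpha';y',q')$ for some $\alpha'\in[-T,T]$.*

*Proof.* Suppose that $|\alpha|,|\alpha'|\le T$, that $(y,q)$ is good, and that the two vectors are close. Put
$$A=k!\,\alpha q^k,\qquad A'=k!\,\alpha'q'^k,\qquad t'=(y'-\theta)/q'.$$
Compare the coefficients of $u^{k-j}$ in (3.1) and multiply by $j!(k-j)!$. This gives integers
$$n_j=At^j-A't'^j+O(N^{j-k})\qquad(0\le j<k).$$

Write $G(y'-q'X)=\sum_{i<m}\tilde g_iX^i$, and put $a_j=\sum_{i<m}\tilde g_in_{i+j}$ for $0\le j\le k-m$. By (4.3) and (4.4),
$$\begin{aligned}a_j&=AG(y'-q't)\,t^j-A'G(\theta)\,t'^j+O(P^mN^{j-k})\\&=Bt^j+O(N^{h+j-k}),\end{aligned}$$
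where $B=AG(y'-q't)\ll N^hQ^k$.

Since $k-2h+m\le k-m$, Lemma 9 applies with $c=2h$. It shows that $a_0q^{2h-k}$ is an integer. Therefore
$$\|\alpha\xi\|\le CN^{h-k}Q^{2h-k}=CP^{2h-m-k},\qquad\text{where }\ \xi=k!\,q^{2h}G(y'-q't),\tag{4.7}$$
and $C$ depends only on $k$ and $T$.

The number $\xi$ depends only on the quadruple $(y,q,y',q')$, and there are at most $P^4$ quadruples. If $|\xi|\ge1$, the set of $\alpha\in[-T,T]$ satisfying (4.7) has measure $O(P^{2h-m-k})$. Let $\mathcal X$ be the union of these sets over all quadruples with $|\xi|\ge1$. It has the stated measure.

If $\alpha\notin\mathcal X$, closeness forces $|\xi|<1$, and so $|G(y'-q't)|<Q^{-2h}$. The polynomial $G$ has degree less than $m$, and its leading coefficient is a nonzero integer. Hence some complex root $\omega$ of $G$ satisfies
$$|y'-q't-\omega|<Q^{-2h/m}=o(Q^{-2}).$$
If two pairs $(y',q')$ and $(y'',q'')$ belong to the same root, then
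$$|(y'-y'')-(q'-q'')t|=o(Q^{-2}).$$
By (4.5) this forces $q'=q''$, and then $y'=y''$. So each root accounts for at most one pair. ∎

### 4.3. Coincidences on one progression

**Lemma 11.** *Let $q\in(Q,2Q]$ be prime and let $1\le\ell\le\ell_0$. Let $F\in\mathbb Z[X]$ have degree at most $k$, and suppose that its reduction modulo $q$ has degree at least $\ell$. Then, for any set $I$ of at most $P$ consecutive integers,*
$$\sum_{x\in I}e(F(x)/q^\ell)\ll P^{1-\rho+\varepsilon}.$$

*Proof.* If $\ell=1$, Weil's bound gives $O(Pq^{-1/2}+q)$, which suffices by (4.2).

Let $\ell\ge2$. Write $x=a+qu$, where $a$ runs over the $q$ integers immediately preceding $I$. Then $u$ runs over a subinterval of $[1,2N]$. By Taylor's formula, $F(a+qu)/q^\ell$ is congruent modulo 1 to a polynomial in $u$ of degree at most $\ell-1$. The coefficient of $u^{\ell-1}$ is $F_1(a)/q$, where $F_1=F^{(\ell-1)}/(\ell-1)!$.

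Since $q>k$, the polynomial $F_1$ is non-constant modulo $q$, so it takes each value at most $k$ times. Thus Lemma 4 applies with $d=\ell-1$, $R=q$ and $M\ll1+qN^{1-\ell}$. The sum is therefore
$$\ll P^{1+\varepsilon}\big(Q^{-1/(\ell(\ell-1))}+N^{-1/\ell}\big)\ll P^{1-\rho+\varepsilon},$$
by the definition of $\rho$ and (4.2). ∎

**Lemma 12.** *Let $(y,q)$ be good, let $|\beta|\le2T$, and suppose that $\mathbf b(\beta;y,q)$ is close to $\mathbf 0$. Then either $\|\beta\|\le P^{-k}$ or $f(\beta)\ll P^{1-\rho+\varepsilon}$.*

*Proof.* There are integers $C_j$ such that
$$\binom kj\beta q^kt^j=C_j+\delta_j,\qquad|\delta_j|\le N^{j-k}\qquad(0\le j<k).$$
Put $a_j=j!(k-j)!\,C_j$, so that $a_j=k!\,\beta q^kt^j+O(N^{j-k})$. Since $q>k$, the integers $a_j$ and $C_j$ are divisible by the same powers of $q$.

Let $\ell\ge0$ be the least integer for which all the numbers
$$v_j=a_jq^{j+\ell-k}\qquad(0\le j<k)$$
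are integers. Lemma 9 with $c=h$ shows that $\ell\le h$.

If $\ell=0$, then $q^k\mid C_0$, and so $\|\beta\|\le(qN)^{-k}\le P^{-k}$. Assume from now on that $\ell\ge1$. By the definition of $v_j$ and the minimality of $\ell$,
$$q\mid v_j\ \text{ for all }j>k-\ell,\qquad q\nmid v_j\ \text{ for some }j\le k-\ell.\tag{4.8}$$

*Step 1: the first $v_j$ form a geometric progression.* Put $z=y-\theta$ and $L=h-m$. Then $|z|\le P$ and $v_j=k!\,\beta q^\ell z^j+O(Q^\ell P^{j-k})$. Hence
$$v_0\ll Q^\ell\le P^L,\qquad v_j=v_0z^j+O(Q^\ell P^{j-k}).$$
If $v_0=0$, this gives $a_j\ll N^{j-k}$, so every $a_j$ vanishes, contrary to (4.8). Thus $|v_0|\ge1$, and it follows that
$$v_0v_{j+1}-v_1v_j\ll|v_0|\,Q^\ell P^{j+1-k}\qquad(0\le j\le k-2).\tag{4.9}$$

For $j<L$ the right side is $O(P^{3L-k})=o(1)$ by (4.1), so the left side vanishes. Write $v_1/v_0=b/r$ in lowest terms, with $r\ge1$. Then $v_L=v_0(b/r)^L$. Hence $r^L\mid v_0$, and so $r\ll P$.

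*Step 2: $\ell\le\ell_0$.* Suppose instead that $\ell\nu>2$; in particular $\ell\ge3$. Multiplying (4.9) by $r/v_0$ gives
$$rv_{j+1}-bv_j\ll Q^\ell P^{2-\ell}=P^{2-\ell\nu}=o(1)\qquad(0\le j\le k-\ell).$$
Therefore
$$rv_{j+1}=bv_j\qquad(0\le j\le k-\ell).\tag{4.10}$$
Since $m<h\le k-\ell$, we have $v_i=v_0(b/r)^i$ for all $i<m$. The case $j=0$ of (4.6), multiplied by $q^{\ell-k}$, now reads
$$0=\sum_{i<m}g_iq^{-i}v_i=v_0\,G(y-b/r).$$

If $q\mid b$, then $q\nmid r$, and this equation gives $q\mid G(y)$, contrary to (4.5). So $q\nmid b$. Starting from $q\mid v_{k-\ell+1}$ and using (4.10) downwards, we find that $q\mid v_j$ for all $j\le k-\ell$. This contradicts (4.8).

*Step 3: conclusion.* Put
$$F(X)=\sum_{j<k}C_jq^{j+\ell-k}X^{k-j}\in\mathbb Z[X].$$
By (4.8), its reduction modulo $q$ has degree at least $\ell$. Taking $u=(x-y)/q$ in the identity (3.1), we obtain
$$\beta\phi(x)=\beta z^k+\frac{F(x-y)}{q^\ell}+\sum_{j<k}\delta_j\Big(\frac{x-y}q\Big)^{k-j}.$$
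The last sum has derivative $O(1/P)$ on $[1,P]$. Partial summation and Lemma 11 give $f(\beta)\ll P^{1-\rho+\varepsilon}$. ∎

### 4.4. Proof of Proposition 8

Let $E$ be a $P^{-k}$-separated subset of $\mathcal E(\lambda)\setminus\mathcal X$, with $R\ge1$ points. Form the list of the vectors $\mathbf b(\alpha;y,q)$, indexed by $\alpha\in E$ and good pairs $(y,q)$.

*The average of $S_N$ over the list is $\gg N/\lambda$.* Fix $\alpha$ and $q$. The excluded residue classes contribute $O(N)$ to $f(\alpha)$. This is at most $P/(2\lambda)$, because $\lambda\le Q^{1/4}$ by (4.2). Every other class has at least $\lfloor P/q\rfloor\gg N$ representatives $y\in(-P,0]$. So (3.2) gives
$$\sum_{y:\ (y,q)\text{ good}}S_N(\mathbf b(\alpha;y,q))\gg NP/\lambda .$$
This sum has $\asymp P$ terms, which proves the assertion. By Chebyshev's estimate for primes, the list has length $\gg RPQ/\log P$.

*A pairwise close sublist has $O(\lambda^2)$ entries.* By Lemma 10, such a sublist involves fewer than $m$ pairs. Fix one of them, and let $\alpha_1,\dots,\alpha_M$ be the points of $E$ that occur with it. Lemma 12 applies to each difference $\alpha_i-\alpha_{i'}$. For each $i$, only $O(1)$ indices $i'$ satisfy $\|\alpha_i-\alpha_{i'}\|\le P^{-k}$.

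Choose $c_i$ of modulus 1 with $c_if(\alpha_i)=|f(\alpha_i)|$. By Cauchy's inequality,
$$\begin{aligned}\Big(\frac{MP}\lambda\Big)^2&\le\Big|\sum_{1\le x\le P}\sum_ic_ie(\alpha_i\phi(x))\Big|^2\le P\sum_{i,i'}|f(\alpha_i-\alpha_{i'})|\\&\ll MP^2+M^2P^{2-\rho+\varepsilon}.\end{aligned}$$
Since $\lambda^2\le P^{2\sigma_0}$ and $2\sigma_0<\rho$, the last term can be absorbed into the left side. Hence $M\ll\lambda^2$.

Lemma 4, with $d=k$, now gives
$$\frac N\lambda\ll NP^\varepsilon\Big(\frac{\lambda^2}{RPQ}\Big)^{1/K}.$$
Thus $R\ll\lambda^{K+2}P^{\nu-2+\varepsilon}$. Adding the measure of $\mathcal X$ completes the proof. ∎

## 5. Proof of Theorem 2

In this section $s=s^*(k)$ and $\Delta=K-s$. We begin with two numerical facts.

First, $s\ge2K/3$. Indeed,
$$s_1-\tfrac23K\ge\tfrac13k(k-5)-3+2\sqrt{2k+2}>0\qquad(k\ge3),$$
and $s_2-\frac23K=\frac13k(k-11)+20\sqrt k>0$.

Second, $s_1\le s_2$ when $k\le64$. Taking $l=\lceil\sqrt{2k+2}\rceil$ gives $s_1\le k^2-k+4\sqrt k$, and this is at most $s_2$ in that range.

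We shall prove that
$$\mu(\lambda)\ll P^\varepsilon\lambda^s\qquad(\lambda\ge1).\tag{5.1}$$
This suffices. Use Lemma 5 for $\lambda\le P^{1/(4k^2)}$, noting that $s\ge2k$, and use (5.1) for larger $\lambda$. We get $\mu(\lambda)\ll\lambda^{s+\varepsilon}$ for all $\lambda\ge1$. Then, for $p>s$,
$$\int_{-T}^T|f|^p\,d\alpha=pP^{p-k}\int_1^\infty\mu(\lambda)\lambda^{-p-1}\,d\lambda\ll P^{p-k}.$$

For an integer $1\le n<k$, put $W=2k+1-n-\Delta/n$. Lemma 6 with $j=k-n$ gives $\mu(\lambda)\ll P^\varepsilon(P\lambda^{-W})^n\lambda^s$. Together with Lemma 7, this shows:
$$\text{(5.1) holds if }\lambda^\Delta\le P\text{ or }\lambda^W\ge P.\tag{5.2}$$

### The case $s=s_1$

Take $n=l-1$, where $l$ attains the minimum defining $s_1$. Then $\Delta=n(2k+1-n)/(n+1)$. Hence $W=\Delta$, and (5.2) covers every $\lambda$.

### The case $s=s_2<s_1$

Here $\kappa=\sqrt k>8$, and
$$\Delta=4k-20\kappa>96,\qquad 0.95k^2\le s\le k^2.$$
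With $n=\lceil2\kappa\rceil$ we have $W\ge W_0:=2k-4\kappa+10$. Note that
$$W_0\ge\tfrac32k,\qquad W_0^2\le4(k-2)^2\le4s.\tag{5.3}$$
By (5.2), we may assume that $\lambda=P^\sigma$ with $1/\Delta\le\sigma\le1/W_0$.

Let $m$ be the least positive integer with $m(m+1)\ge2k$. Then $|m-\sqrt{2k}|<1/2$, so $1.35\kappa\le m\le1.5\kappa$. Put $h=\lceil s\sigma/2\rceil$ and $\nu=m/h$.

We check the hypotheses of Proposition 8. First,
$$\nu\le\frac{3\kappa}{s\sigma}\le\frac{3\kappa\Delta}s\le\frac1{0.95}\Big(\frac{12}\kappa-\frac{60}{\kappa^2}\Big)\le\frac{0.6}{0.95}<\frac23.\tag{5.4}$$
By (5.3) we also have $h\le k/3+1\le0.35k$. These bounds give (4.1), and show that $\nu\ge7/(2\kappa)$. Since $\nu^2(1-\nu)$ increases on $[0,2/3]$,
$$\rho\ge\frac{\nu^2(1-\nu)}4\ge\frac{49}{16k}\cdot\frac9{16}>\frac4{3k}.$$
So we may take $\sigma_0=2/(3k)$, and $\sigma\le\sigma_0$ by (5.3). There are at most $k$ possible values of $h$, so the proposition applies uniformly in $\sigma$.

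The first term in Proposition 8 satisfies
$$P^{2h-m+4}\le P^{s\sigma+6-m}\le\lambda^s,$$
because $m\ge6$. The second term is at most $P^\varepsilon\lambda^s$ provided that $\nu+(\Delta+2)\sigma\le2$. By (5.4), it suffices to show that
$$\Phi(\sigma):=\frac{3\kappa}{s\sigma}+(\Delta+2)\sigma\le2.$$
The function $\Phi$ is convex, so we need only check the endpoints. By (5.4) and (5.3) respectively,
$$\Phi(1/\Delta)\le\frac23+1+\frac2\Delta<2,\qquad\Phi(1/W_0)\le\frac{12\kappa+\Delta+2}{W_0}=\frac{4k-8\kappa+2}{2k-4\kappa+10}<2.$$
This proves (5.1), and with it Theorem 2. ∎

**Remark.** For individual $k$ one can do better than $s^*(k)$. Take $k=20$, $s=388.5$ and $n=6$, so that $\Delta=31.5$ and $W=29.75$. In the range $1/\Delta\le\sigma\le1/W$ left by (5.2), apply Proposition 8 with $m=6$ and $h=7$. Here $\rho=1/14>2/W$, and
$$2h-m+4=12<s/\Delta,\qquad \tfrac67+(\Delta+2)/W<2.$$
So (5.1) holds with $s=388.5$. By §6, 389 variables then suffice in both the shifted and the classical problem. The bounds of [2] and [15] are 415 and 391 respectively.

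## 6. The asymptotic formulae

**Proof of Theorem 1.** We use a form of the Davenport–Heilbronn–Freeman method [9]. Put $P=\lfloor\tau^{1/k}\rfloor+3$. Every solution has all $x_i\le P$, and $\tau P^{-k}\to1$.

Fix $T\ge1$ and take $w_\pm$ from (S). Fourier inversion gives $I_-\le\mathcal N(\tau)\le I_+$, where
$$I_\pm=\int_{-T}^Tf_{\theta_1}(\alpha)\cdots f_{\theta_s}(\alpha)\,e(-\alpha\tau)\,\widehat w_\pm(\alpha)\,d\alpha .$$

Fix $\lambda\ge1$, and suppose that $|\alpha|\le T$ and $|f_{\theta_1}(\alpha)|\ge P/\lambda$. The integers given by Lemma 5 satisfy
$$a\ll_\lambda1,\qquad k\theta_1a-a'\ll_\lambda P^{1-k}.$$
Since $\theta_1$ is irrational, this forces $a=0$ once $P$ is large. Hence $|\alpha|\le B_0P^{-k}$, for some $B_0=B_0(\lambda)$ independent of $P$.

Fix $B\ge B_0$, and choose $0<\delta<1$ with $s-\delta>s^*(k)$. By Hölder's inequality and Theorem 2, the range $BP^{-k}<|\alpha|\le T$ contributes to $I_\pm$ an amount
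$$\ll(P/\lambda)^\delta\int_{-T}^T|f_{\theta_1}|^{1-\delta}|f_{\theta_2}\cdots f_{\theta_s}|\,d\alpha\ll\lambda^{-\delta}P^{s-k}.$$
The implied constant is independent of $\lambda$ and $B$.

Put $v(\gamma)=\int_0^1e(\gamma\xi^k)\,d\xi$. By convergence of Riemann sums, $P^{-1}f_{\theta_i}(\gamma P^{-k})\to v(\gamma)$ uniformly for $|\gamma|\le B$. So the range $|\alpha|\le BP^{-k}$ contributes
$$P^{s-k}\Big((2\eta\pm1/T)\int_{-B}^Bv(\gamma)^se(-\gamma)\,d\gamma+o(1)\Big).$$
As $B\to\infty$, this integral tends to the classical singular integral $\Gamma(1+1/k)^s/\Gamma(s/k)$; see [8, Chapter 4].

Letting $\tau$, then $B$, then $\lambda$ tend to infinity, we obtain
$$\lim_{\tau\to\infty}\tau^{1-s/k}I_\pm=(2\eta\pm1/T)\,\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}.$$
Since $T$ is arbitrary, (1.1) follows. ∎

**Proof of Corollary 3.** Let $s>s^*(k)$ be an integer. To represent a large integer $n$, take $P=\lfloor n^{1/k}\rfloor$ and use the major and minor arcs of [12, §4.4]. Since $s\ge\max(5,k+1)$, the major arcs give the Hardy–Littlewood main term with error $o(P^{s-k})$, by [12, Theorem 4.4].

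On the minor arcs, Weyl's inequality gives $f_0(\alpha)\ll P^{1-c}$ for some $c=c(k)>0$. Choose $\delta>0$ with $s-\delta>s^*(k)$. By Theorem 2 with $\theta=0$, the minor arcs contribute
$$\ll P^{(1-c)\delta}\int_0^1|f_0|^{s-\delta}\,d\alpha\ll P^{s-k-c\delta}.$$
Hence $\widetilde G(k)\le\lfloor s^*(k)\rfloor+1$. ∎
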